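\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bP}{\mathbb P}\newcommand{\bT}{\mathbb T}
\newcommand{\bS}{\mathbb S}\newcommand{\bH}{\mathbb H}
\newcommand{\cV}{\mathcal V}\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}\newcommand{\ft}{\mathfrak t}
\newcommand{\vt}{\vartheta}\newcommand{\eps}{\epsilon}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\SL}{\operatorname{SL}}
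\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stokes data of Joyce structures]{Stokes data of the Joyce structures on spaces of quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bridgeland used isomonodromy to put a meromorphic Joyce structure on the space of holomorphic quadratic differentials with simple zeroes. We prove that it has canonical twistor co-ordinates, and that at every point of the base their Stokes factors are given by the Donaldson-Thomas invariants of Haiden's category. These co-ordinates solve the associated Riemann-Hilbert problem on discs tangent to the origin, and we characterise the solution by a minimality property. We also prove that at a generic differential the problem as originally posed, on half-planes, has no solution for any constant term.
\end{abstract}

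\maketitle

\section{Introduction}

Fix $g>1$, and let $M$ be the moduli space of pairs $(C,Q)$, where $C$ is a smooth projective curve of genus $g$ and $Q$ is a holomorphic quadratic differential with simple zeroes. The main theorem of Bridgeland's paper \cite{B} is that isomonodromic deformations of connections $\nabla-\eps^{-1}\Phi$ on $C$ define a meromorphic Joyce structure on $M$.

Joyce structures were introduced in \cite{B2} to encode Donaldson-Thomas (DT) invariants, and $M$ is locally the space of stability conditions on a three-dimensional Calabi-Yau category constructed by Haiden \cite{H}. However the axioms of a Joyce structure do not mention these invariants, and \cite{B} proves no relation between the two. The expected relation is that the Joyce structure solves the Riemann-Hilbert (RH) problems of \cite{B1}, and this is left open in \cite[Section 1.1]{B}.

In this paper we strengthen Bridgeland's theorem by showing that the Stokes data of his Joyce structure are exactly Haiden's invariants. We also settle the question about the RH problem. The answer is positive on discs tangent to the origin, and negative on the half-planes required in \cite{B1}.

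\subsection{Statement of results}

Full definitions are in Section \ref{setting}. A point $m\in M$ has a spectral curve $\Sigma$ with a one-form $\lambda$, a lattice $\Gamma=H_1(\Sigma,\bZ)^-$, a period map $Z\colon\Gamma\to\bC$ and a torus $\bT=\operatorname{Hom}(\Gamma,\bC^*)$. The DT invariants define a formal automorphism $\bS(\Delta)$ of $\bT$ for each sector $\Delta\subset\bC^*$ of angle less than $\pi$. The rays which contribute to these automorphisms are called active. For a ray $r=\bR_{>0}e^{i\vt}$ and $c>0$ we consider the half-plane and the disc
\[\bH_r=\{\eps:\Re(e^{i\vt}/\eps)>0\},\qquad D_r(c)=\{\eps:\Re(e^{i\vt}/\eps)>c\}.\]

The Joyce structure is a pencil of non-linear connections $h_\eps$ on a bundle over $M$ with fibre $\bT$. It is regular along a dense open subset $\bT^\circ$ of the fibre. Denote points of the bundle by $(z,\xi)$, where $z$ is the period map and $\xi\in\bT$. A \emph{canonical chart} for $r$ is a homogeneous $\bT$-valued function $X(z,\xi,\eps)$ which is constant on the leaves of $h_\eps$, and asymptotic to $e^{-z/\eps}\xi$ as $\eps\to0$ in subsectors of $\bH_r$. The definition involves only the Joyce structure.

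\begin{thm}\label{A}
Let $m$ be any point of $M$. For each non-active ray $r$ the Joyce structure of \cite{B} has a canonical chart $X_r$ at $m$. It is unique if $r$ is disjoint from $Z(\Gamma)$. If non-active rays $r_1,r_2$, in clockwise order, bound a sector $\Delta$ of angle less than $\pi$, then
\[X_{r_2}=\bS(\Delta)\circ X_{r_1}\]
for small $\eps$ in any closed subsector of $\bH_{r_1}\cap\bH_{r_2}$, the series $\bS(\Delta)$ being absolutely convergent there. In particular the Joyce structure determines the DT invariants.
\end{thm}

The RH problem with constant term $\xi$ asks for maps $Y_r\colon\bH_r\to\bT$ with these jumps (RH1), with asymptotics $e^{-Z/\eps}\xi$ at $0$ (RH2), and with polynomial growth at $\infty$. By a \emph{local solution} we mean a solution of (RH1) and (RH2) for small $\eps$ in subsectors. We shall see that every local solution has an expansion $e^{Z/\eps}Y_r=\xi\exp(\eps y_1+O(\eps^2))$ with $y_1\in H^1(\Sigma,\bC)^-$, and we put
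\[N(Y)=\frac1{2\pi i}\int_\Sigma y_1\wedge\lambda.\]
When $\xi\in\bT^\circ$, a local solution also determines a family of $\SL_2(\bC)$ local systems on $C$ over a punctured disc. We call the solution \emph{global} if this family extends over $\bP^1\setminus\{0\}$. This replaces the condition at $\infty$.

\begin{thm}\label{Bthm}
Take any $m\in M$ and $\xi\in\bT^\circ$, and set $Y^J_r(\eps)=X_r(Z,\xi,\eps)$.
\begin{itemize}
\item[(i)] There is $c>0$, independent of $r$, such that $Y^J_r$ extends holomorphically to $D_r(c)$. Condition {\rm(RH1)} holds on the intersections of these discs, and {\rm(RH2)} holds as $\eps\to0$ in the whole disc.
\item[(ii)] The solution $Y^J$ is global. If $Y$ is any global solution with constant term $\xi$, then $N(Y)-N(Y^J)$ is a non-negative integer, and it vanishes only if $Y=Y^J$.
\end{itemize}
\end{thm}

One would like to take $c=0$. This is impossible, for our solution or any other.

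\begin{thm}\label{Cthm}
Let $m\in M$ be generic, and let $\xi\in\bT$ be arbitrary. There is no local solution with constant term $\xi$ for which every $Y_r$ extends meromorphically to $\bH_r$. In particular the Riemann-Hilbert problem \cite[Problem 4.3]{B1} for Haiden's category has no solution at $m$.
\end{thm}

Generic points, in the sense of \cite{H}, have full measure in $M$. Theorem \ref{Cthm} allows poles, requires the asymptotics only in subsectors, and assumes nothing at $\infty$.

\subsection{Relation to earlier work}

Bridgeland and Masoero \cite{BM} related a Joyce structure to the RH problem for the $A_2$ quiver. For meromorphic differentials, Allegretti \cite{All} solved a weak form of the problem using Fock-Goncharov co-ordinates and exact WKB analysis, following Gaiotto, Moore and Neitzke \cite{GMN2}. Both use the poles of the differential to triangulate the surface. For holomorphic differentials a typical trajectory is dense, and so are the active rays. Formal solutions of general Joyce structures are studied by Tulli \cite{T}, and convergent wall-crossing automorphisms by Kontsevich and Soibelman \cite{KS2}. Obstructions to the RH problem in other examples appear in \cite{Bar,CT}.

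Our charts are the shear-bend co-ordinates of Thurston and Bonahon \cite{Bon}, obtained by abelianisation \cite{GMN3,HN}. Fenyes \cite{Fen} extended abelianisation to closed surfaces using hyperbolic dynamics. Horn and M\"oller \cite{HM} proved the wall-crossing formula for geodesic counts by spectral networks, and the sequel \cite{HM2} shows that non-abelianisation maps of closed surfaces in different directions are related by wall-crossing automorphisms. Sections \ref{abel} and \ref{cross} overlap with these works. We give independent proofs because we need active directions and uniform estimates. What is new here is the relation with the Joyce structure and the results on the RH problem.

\subsection{Summary of the argument}

For small $\eps$ the connection $\nabla-\eps^{-1}\Phi$ has a line of decaying sections along each trajectory of $Q$. Across the trajectories this line varies only by a summable series of jumps, and so defines a rank one local system on $\Sigma$. Its holonomy is $X_r$. It depends only on the monodromy, and is therefore constant along $h_\eps$.

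Any two charts differ by a periodic function of $z/\eps$, much as in the classification of saddle-nodes by Martinet and Ramis \cite{MR}. The Fourier series of this function has strongly constrained support. This reduces Theorem \ref{A} to a computation at a single active ray.

For Theorem \ref{Cthm}, meromorphic continuation prevents the holonomy of long closed geodesics from taking the value $1$. This forces a certain harmonic function to be non-negative. The jump across one cylinder makes it negative near the edge of the half-plane.

\subsection*{Plan of the paper}
Section \ref{setting} states what we use from \cite{B} and \cite{H}. Section \ref{abel} constructs the abelianisation, Section \ref{cross} computes its jump at an active ray, and Section \ref{wkb} gives its asymptotics. The three theorems are proved in Sections \ref{stokes}, \ref{discs} and \ref{half} respectively.

\subsection*{Conventions and notation}
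Curves carry level structures, as in \cite{B}, so that $M$ is a manifold. We identify a ray with its direction $\vt$. Sectors $S$ in the $\eps$-plane are open and convex. We write $S\Subset H$ if $\overline S\setminus\{0\}\subset H$, and put $S_\rho=\{\eps\in S:|\eps|<\rho\}$. The intersection number $\la\gamma,\beta\ra$ counts $+1$ when $\beta$ crosses $\gamma$ from right to left. We fix a norm on $\Gamma\otimes\bC$ and use the dual norm on its dual. The letter $A$ denotes various positive constants.

\section{The Joyce structure and the DT invariants}\label{setting}

This section recalls the two objects to be compared, and defines canonical charts and local solutions.

\subsection{The Joyce structure}

Let $p\colon\Sigma\to C$ be the double cover on which $Q=\lambda^2$. Let $\sigma$ be its involution, $R$ its ramification locus, and $\Sigma^\circ=\Sigma\setminus R$. The lattice $\Gamma$ of anti-invariant cycles has rank $n=6g-6$, and its intersection form is non-degenerate. Put $\ft=\operatorname{Hom}(\Gamma,\bC)=H^1(\Sigma,\bC)^-$ and $Z=[\lambda]\in\ft$. Periods identify a neighbourhood of $m$ with a ball $B\subset\ft$ centred at $Z$. The torus bundle $T_M^\#$ of \cite{B} becomes $B\times\bT$.

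Choose a spin structure on $C$. The local square roots of $\lambda$ in $p^*(\omega_C^{1/2})$ span a rank one local system $L_0$ on $\Sigma^\circ$, with monodromy $-1$ around each point of $R$.

A Joyce structure includes a pencil $h_\eps=h+\eps^{-1}v$ of flat symplectic connections on $T_M^\#\to M$, where $v(\partial/\partial z_i)=\xi_i\,\partial/\partial\xi_i$. We use the main theorem of \cite{B} in the following form.

\begin{thm}[{\cite[Sections 4, 5 and 7]{B}}]\label{bridge}
There is a meromorphic Joyce structure on $M$, regular on an open subset of $T_M^\#$ which meets each fibre in the complement $\bT^\circ$ of a proper analytic subset. Locally on this subset there is a holomorphic family of stable $\SL_2(\bC)$ bundles $E$ with connection $\nabla$ and Higgs field $\Phi$, unique up to twisting by a local system with monodromy $\pm1$, such that:
\begin{itemize}
\item[(i)] $\frac12\tr(\Phi^2)=Q$, and for fixed $(C,E)$ the map $\Phi\mapsto\tr(\Phi^2)$ is \'etale at $\Phi$;
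\item[(ii)] $E=p_*(L)$, and over $\Sigma^\circ$ we have $p^*(E)=L\oplus\sigma^*(L)$ and $\Phi=\operatorname{diag}(\lambda,-\lambda)$;
\item[(iii)] if $(\partial,\sigma^*\partial)$ is the diagonal part of $\nabla$, then $\xi(\gamma)$ is the parallel transport of $\sigma^*(L,\partial)\otimes L_0^{-1}$ along $\gamma$;
\item[(iv)] the leaves of $h_\eps$ are the isomonodromic families of $\nabla-\eps^{-1}\Phi$.
\end{itemize}
\end{thm}

With this convention, adding a closed anti-invariant form $\alpha$ to $\partial$ multiplies $\xi(\gamma)$ by $\exp\int_\gamma\alpha$.

\begin{defn}
A chart is a holomorphic map $X\colon B\times U\times S_\rho\to\bT$, where $B\times U$ lies in the above open subset, such that
\begin{itemize}
\item[(F1)] $X(-,-,\eps)$ is constant on the leaves of $h_\eps$;
\item[(F2)] $X(tz,\xi,t\eps)=X(z,\xi,\eps)$ for $t$ near $1$;
\item[(F3)] $e^{z/\eps}X(z,\xi,\eps)\to\xi$ uniformly as $\eps\to0$.
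\end{itemize}
A canonical chart for $r$ at $m$ is a compatible system of charts, one for each open $U\Subset\bT^\circ$ and each $S\Subset\bH_r$. The ball $B$ and the radius $\rho$ may depend on $U$ and $S$, and may be shrunk.
\end{defn}

\subsection{The DT invariants}

We consider formal maps
\begin{equation}\label{formal}
G(x)=x\cdot\exp\Big(\sum_{\gamma\ne0}G_\gamma\,x(\gamma)\Big),\qquad x\in\bT,\quad G_\gamma\in\ft .
\end{equation}
Those supported in a closed strictly convex cone $\cK\subset\Gamma\otimes\bR$ form a group. A linear function positive on $\cK\setminus\{0\}$ will be called a height. Only finitely many classes in $\cK$ have height below a given bound, and composition is well defined modulo the others.

Let $e$ be a saddle connection on $C$ of direction $\vt$. We denote by $\hat e\in\Gamma$ its inverse image in $\Sigma$, oriented so that $\lambda$ has argument $\vt$. The core curve of a maximal flat cylinder $\cC$ defines a class $\hat\cC$ in the same way. The point $m$ is \emph{generic} if in each direction all these classes are proportional. Haiden \cite[Theorem 1.3]{H} proves that for generic $m$ the invariants of his category are
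\[\Omega(\gamma)=\#\{e\text{ with distinct end-points}:\hat e=\gamma\}-2\,\#\{\cC:\hat\cC=\gamma\},\]
and that they satisfy the wall-crossing formula of \cite{KS1}.

In \cite{B1} the automorphism of a ray is $x_\beta\mapsto x_\beta\prod(1-x_\gamma)^{\Omega(\gamma)\la\gamma,\beta\ra}$, on a twisted form of $\bT$. We untwist it by the standard quadratic refinement \cite[Section 3]{KZ}, whose value on a simple closed curve in $\Sigma^\circ$ of turning number $k$ is $(-1)^{k+1}$. This is $-1$ on $\hat e$ when $e$ has distinct end-points, and $+1$ on $\hat\cC$. What we use from DT theory is then the following.

\begin{itemize}
\item[(D1)] For each $m$ and each ray $\ell$ there is a formal map $\bS(\ell)$, supported on classes with $Z(\gamma)\in\ell$ and $\|\gamma\|\le A|Z(\gamma)|$. The ray is active if $\bS(\ell)\neq1$. The map $\bS(\Delta)$ is obtained by applying the $\bS(\ell)$ with $\ell\subset\Delta$ in clockwise order.
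\item[(D2)] If $m$ is generic then
\begin{equation}\label{Sell}
\bS(\ell)(x)(\beta)=x(\beta)\prod_e\big(1+x(\hat e)\big)^{\la\hat e,\beta\ra}\prod_\cC\big(1-x(\hat\cC)\big)^{-2\la\hat\cC,\beta\ra}.
\end{equation}
The products are over the saddle connections with distinct end-points, and the cylinders, of direction $\ell$.
\item[(D3)] If the boundary rays of $\Delta$ are disjoint from $Z(\Gamma)$, then each coefficient of $\bS(\Delta)$ is constant on a neighbourhood of $m$.
\end{itemize}
Property (D3) is the wall-crossing formula. It determines the invariants at non-generic points.

\subsection{The Riemann-Hilbert problem}

\begin{defn}
A local solution with constant term $\xi\in\bT$ assigns to each non-active ray $r$ a holomorphic $\bT$-valued function $Y_r$, defined for small $\eps$ in each $S\Subset\bH_r$, such that:
\begin{itemize}
\item[(RH1)] if $r_1,r_2$, in clockwise order, bound an acute sector $\Delta$, then $Y_{r_2}=\bS(\Delta)(Y_{r_1})$ for small $\eps$ in each $S\Subset\bH_{r_1}\cap\bH_{r_2}$;
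\item[(RH2)] $e^{Z/\eps}Y_r(\eps)\to\xi$ as $\eps\to0$ in each $S\Subset\bH_r$.
\end{itemize}
\end{defn}

The series in (RH1) converges by (RH2) and the estimate \eqref{bounds} below.

\section{Abelianisation on a closed surface}\label{abel}

In this section $m$ is fixed. To a suitable $\SL_2(\bC)$ local system $\cV$ on $C$ and a direction $\vt$ we associate two points $X_{\vt\pm}(\cV)\in\bT$.

\subsection{Hyperbolic local systems}

The form $\lambda$ makes $\Sigma$ a translation surface with cone points $R$. Given $\vt$ we use local co-ordinates $x+iy=e^{-i\vt}\int\lambda$, so that the upper side of a line of direction $\vt$ is its left side. A point is \emph{regular} if the line through it never meets $R$. Each point of $\Sigma^\circ$ lies on an \emph{upper leaf} and a \emph{lower leaf}. These are the unit speed paths $\bR\to\Sigma$ obtained as limits of lines through regular points just above and just below it.

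Fix a hermitian metric on the flat bundle $\cV$, compatible with its volume form. We call $\cV$ \emph{hyperbolic} over an open interval $I$ of directions if there are $A,K>0$ such that along each leaf with direction in $I$ there are flat sections $a,b$ satisfying
\begin{equation}\label{hyp}
a\wedge b=1,\qquad |a(t)|\,|b(t')|\le Ae^{-K(t'-t)}\quad\text{for }t\le t'.
\end{equation}
Since $|a||b|\ge1$, the section $b$ decays exponentially in forward time and $a$ in backward time. The lines they span are thereby unique, and we denote them by the same letters.

We measure the distance between lines by $d(s,s')=|s\wedge s'|/|s||s'|$, so that $d(a,b)\geq 1/A$. Suppose two leaves have lifts to the universal cover which are at bounded distance at times $0$ and $T>0$. Evaluating the constant $b\wedge b'$ at time $T$ shows that at time $0$
\begin{equation}\label{wr}
d(b,b')=O(e^{-2KT}).
\end{equation}
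The same holds for $a$ in backward time. In particular $b$ and $a$ depend continuously on the forward and backward halves of the leaf respectively.

The following standard lemma will be used twice.

\begin{lemma}\label{ric}
Consider on $\bR$ the system $\dot\psi_1=P\psi_1+P_{12}\psi_2$, $\dot\psi_2=P_{21}\psi_1-P\psi_2$. Suppose that $A\geq1$ and
\[\Big|\exp\Big(-2\int_t^{t'}P\Big)\Big|\le Ae^{-2K(t'-t)}\quad(t\le t'),\qquad |P_{12}|,|P_{21}|\le\delta\le K/2A.\]
Then there are solutions $a\in\bC\cdot(1,u_a)$ and $b\in\bC\cdot(u_b,1)$ with $|u_a|,|u_b|\le A\delta/K$. They satisfy \eqref{hyp} with exponent $K/2$ and a constant depending only on $A$. The functions $u_a,u_b$ depend holomorphically on the coefficients.
\end{lemma}

\begin{proof}
The Riccati equation for $u=u_b$ follows from
\[u(t)=-\int_t^\infty\exp\Big(-2\int_t^{t'}P\Big)\big(P_{12}-P_{21}u^2\big)(t')\,dt'.\]
The right side is a contraction of the ball $\sup|u|\le1$ into the ball of radius $A\delta/K\le\frac12$. The corresponding solution has $\dot\psi_2/\psi_2=-P+P_{21}u$, which gives the decay. Reversing time gives $a$. Finally $|1-u_au_b|\ge\frac34$ gives $|a||b|=O(|a\wedge b|)$.
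\end{proof}

\subsection{The rank one local systems}

Let $\cV$ be hyperbolic over $I$, and take $\vt\in I$. Let $J\subset\Sigma^\circ$ be a compact arc transverse to the leaves, parameterised by $y$, and let $V$ be the space of flat sections along $J$. Write $a(y),b(y)\in\bP(V)$ for the lines of the upper leaf through $y$. The lines of the lower leaf are the left limits $a(y-),b(y-)$.

Let $t^\pm(y)\in(0,\infty]$ be the time taken to reach $R$ from $y$, forwards and backwards respectively. There are finitely many separatrices, and return times to $J$ are bounded below. So the number of $y$ with $t^\pm(y)\in[k,k+1]$ is bounded independently of $k$. The atomic measures
\[\nu^\pm=\sum_y e^{-2Kt^\pm(y)}\delta_y\]
are therefore finite. If $T$ is the minimum of $t^+$ on $(y,y']$, the upper leaves through $y$ and $y'$ bound a strip up to time $T$. Hence \eqref{wr} gives
\begin{equation}\label{dom}
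d(b(y),b(y'))=O\big(\nu^+(y,y']\big),\qquad d(a(y),a(y'))=O\big(\nu^-(y,y']\big).
\end{equation}
Call a function whose increments are dominated in this way by a finite atomic measure a \emph{jump function}. Such a function is right-continuous and is the sum of its jumps. Lipschitz functions of jump functions are jump functions.

As $\vt'$ decreases to $\vt$, a leaf of direction $\vt'$ through $y$ converges to the upper leaf in forward time and to the lower leaf in backward time. As $\vt'$ increases to $\vt$ the opposite happens. It follows that
\begin{equation}\label{trans}
d(b(y),a(y-))\quad\text{and}\quad d(b(y-),a(y))\quad\text{are bounded below.}
\end{equation}

\begin{defn}
A section of $\cL_{\vt+}$ over $J$ is a jump function $s\colon J\to V$ such that $s(y)\in b(y)$ and $s(y)-s(y-)\in a(y-)$. For $\cL_{\vt-}$ we require instead that $s(y)-s(y-)\in a(y)$.
\end{defn}

By \eqref{dom} we can choose a jump function $s_0(y)\in b(y)$ bounded away from zero. For $s=fs_0$, the condition prescribes the ratios $f(y)/f(y-)$. By \eqref{dom} and \eqref{trans} these are $1+O(\nu^+\{y\})$, and bounded away from zero. So $f$ is given, up to scale, by an absolutely convergent product. The sections thus form a line. A section of norm $1$ at one point is bounded above and below, and has jumps $O(\nu^+\{y\})$. All these bounds are locally uniform in $\vt$.

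Since $a$ and $b$ are constant along leaves, this defines rank one local systems $\cL_{\vt\pm}$ on $\Sigma^\circ$. The fibre at a regular point is the line $b$.

\subsection{Monodromy at a zero}

Let $\pi_1,\pi_2,\pi_3$ be the prongs of direction $\pm e^{i\vt}$ at a zero of $Q$, in anticlockwise order, with indices modulo $3$. Let $l_i$ be the line $b$ of the leaf which runs outwards along the left side of $\pi_i$.

\begin{lemma}\label{zero}
The lines $l_i$ are distinct. Choose non-zero $s_i\in l_i$ with $s_1+s_2+s_3=0$. Anticlockwise transport in $\cL_{\vt+}$, from the left side of the outgoing lift of $\pi_i$ to that of $\pi_{i+2}$, sends $s_i$ to $-s_{i+2}$. Both $\cL_{\vt\pm}$ have monodromy $-1$ around each point of $R$.
\end{lemma}

\begin{proof}
The path crosses the incoming lift of $\pi_{i+1}$ and then the outgoing lift of $\pi_{i+2}$. For each of them the lower side is the sector lying between the two, where $a=l_{i+1}$. By \eqref{trans} this line differs from $l_i$ and $l_{i+2}$. Both jumps lie in $l_{i+1}$, so the transport is the projection $l_i\to l_{i+2}$ along $l_{i+1}$. Three such steps make a loop around the point of $R$. The argument for $\cL_{\vt-}$ is the mirror image.
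\end{proof}

Thus $\cL_{\vt\pm}\otimes L_0^{-1}$ extends to $\Sigma$. We define $X_{\vt\pm}(\cV)(\gamma)$ to be its parallel transport along $\gamma\in\Gamma$. As $p_*(\gamma)=0$, this is unaffected by changing the spin structure or twisting $\cV$ by a local system with monodromy $\pm1$.

\subsection{Dependence on parameters}

\begin{lemma}\label{hol}
Hyperbolicity over $I$ is an open condition on $\cV$, and $X_{\vt\pm}(\cV)$ is holomorphic in $\cV$.
\end{lemma}

\begin{proof}
Using a partition of unity, realise a small holomorphic deformation of $\cV$ by flat connections on a fixed smooth bundle. Along a leaf take the bounded unimodular frame $(a/|a|,|a|\,b)$ defined by $\cV$. The undeformed system is diagonal with $P=\frac{d}{dt}\log|a|$, and the deformation is uniformly small. By Lemma \ref{ric} the deformed systems are uniformly hyperbolic, and their lines vary holomorphically. Transport along a transverse arc is then a uniformly convergent product of holomorphic functions.
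\end{proof}

\begin{lemma}\label{lim}
The points $X_{\vt'\pm}(\cV)$ tend to $X_{\vt+}(\cV)$ as $\vt'$ decreases to $\vt$, and to $X_{\vt-}(\cV)$ as $\vt'$ increases to $\vt$.
\end{lemma}

\begin{proof}
The two statements are mirror images, and we prove the first. Any loop is homotopic to a polygon whose sides are transverse to $\vt$ and whose vertices are regular. Let $J$ be a side, and take $T$ large. Let $c_1<\dots<c_k$ include all points of $J$ with $\min(t^+,t^-)\le T+1$, where $1\le k=O(T)$. Choose regular points $y_0<c_1<y_1<\dots<c_k<y_k$, with $y_0$ and $y_k$ the ends of $J$. Put $a_j=a(y_j)$ and $b_j=b(y_j)$, for the direction $\vt$.

Let $\vt'-\vt>0$ be sufficiently small. A line of direction $\vt'$ starting in $[c_j,y_j]$ stays, for forward time $T$, in the non-singular strip above $c_j$. So for the direction $\vt'$ we have $t^+>T$ and $d(b,b_j)=O(e^{-2KT})$ on this interval. Likewise, on $[y_{j-1},c_j]$ both one-sided values of $a$ are within $O(e^{-2KT})$ of $a_{j-1}$.

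Let $s$ be a section of $\cL_{\vt'\pm}$ with $|s(y_0)|=1$, and let $\alpha\in a_{j-1}$ be a unit vector. The jumps of $s$ in $(y_{j-1},c_j]$ have bounded total size and make an angle $O(e^{-2KT})$ with $\alpha$. Those in $(c_j,y_j]$ have total size $O(e^{-2KT})$. Hence
\[\big(s(y_j)-s(y_{j-1})\big)\wedge\alpha=O(e^{-2KT}).\]
The same holds for $\cL_{\vt+}$, whose jump at $c_j$ lies in $a(c_j-)$. By \eqref{wr} and \eqref{trans} the lines $b_j$ and $a_{j-1}$ are uniformly transverse. So in each of these local systems, transport from $y_{j-1}$ to $y_j$ is the projection $b_{j-1}\to b_j$ along $a_{j-1}$, up to a relative error $O(e^{-2KT})$. The total error along $J$ is $O(Te^{-2KT})$, and $T$ was arbitrary.
\end{proof}

\section{Crossing an active ray}\label{cross}

In this section $m$ is generic, and $\ell$ is a ray of direction $\vt$. We prove the following version of the jump formulae of \cite{GMN2,GMN3}.

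\begin{prop}\label{jump}
Let $\cV$ be hyperbolic over an interval containing $\vt$, and put $x=X_{\vt+}(\cV)$. If $|x(\hat e)|<1$ for all saddle connections $e$ of direction $\vt$, then $X_{\vt-}(\cV)=\bS(\ell)(x)$.
\end{prop}

\subsection{Configurations of saddle connections}

Let $\mathcal G\subset C$ be the graph formed by the saddle connections of direction $\vt$. The next lemma can be extracted from \cite{MZ}, but a direct proof is short.

\begin{lemma}\label{config}
Each component of $\mathcal G$ is either a single edge with distinct end-points, or a cycle of one or two edges which bounds a cylinder on exactly one side.
\end{lemma}

\begin{proof}
Write $e\to f$ for a corner of angle $\pi$ at which $f$ follows $e$ anticlockwise. For $e\ne f$, the number $\la\hat e,\hat f\ra$ is up to sign the number of corners $e\to f$ minus the number of corners $f\to e$. It vanishes since $m$ is generic. So if two edges which are not loops share a vertex, they share both vertices, and bound a bigon with angles $\pi$. Vertices have valency at most three. Besides the components listed, this leaves a theta graph bounding three such bigons, an edge with a loop at both ends, and an edge with a loop at one end.

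Call a component of $C\setminus\mathcal G$ \emph{split} if $p$ is a trivial cover over it. On such a face the leaves can be oriented, and by Stokes' theorem its top sides and its bottom sides have the same total length. So it has at least two sides. Define the excess of a face to be its number of sides, minus $2$ if it is split.

The relations between the classes $\hat e$ come from $H_2(\Sigma,p^{-1}\mathcal G;\bQ)^-$, whose dimension is the number $k$ of split faces. Since the $\hat e$ are proportional, $\mathcal G$ has at most $k+1$ edges. Thus the total excess is at most $2$.

A boundary circle with $j$ sides and all angles $\pi$ bounds a cylinder, and contributes $j-1$ to the excess. This rules out the first two extra cases, which each contribute $3$. In the third case there is a boundary circle with sides $e,f,f$ and angles $\pi,3\pi,\pi$. Its face must be split, and these sides are all top sides or all bottom sides. So that face has exactly one more side, of length $|e|+2|f|$, and every other face has two sides of equal length. The number of sides of length $|e|+2|f|$ is then odd. This is absurd, since each edge has two sides.
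\end{proof}

\subsection{Proof of Proposition \ref{jump}}

The rules defining $\cL_{\vt+}$ and $\cL_{\vt-}$ differ only where both $a$ and $b$ jump, that is, on saddle connections. Let $(a,b)$ and $(a_-,b_-)$ be the lines of the upper and lower leaves along a lift of $e$ to $\Sigma$. Upward transport is the projection $b_-\to b$, along $a_-$ for $\cL_{\vt+}$ and along $a$ for $\cL_{\vt-}$. The ratio of the second to the first is
\[q_e=\frac{(b_-\wedge a)(b\wedge a_-)}{(b_-\wedge a_-)(b\wedge a)}.\]
Passing to the other lift exchanges $b\leftrightarrow a_-$ and $b_-\leftrightarrow a$, which leaves $q_e$ unchanged. Therefore
\begin{equation}\label{kwall}
X_{\vt-}(\cV)(\beta)=x(\beta)\prod_e q_e^{\la\hat e,\beta\ra}.
\end{equation}

We next compute $x(\hat e)$. Lift $e$ to the universal cover of $C$, where it runs from a zero $o$ to a different zero $o'$. Apply Lemma \ref{zero} at both ends with $\pi_1=e$, using primes for $o'$. Then $l_1=l_3'=b$ and $l_1'=l_3=a_-$. Write $s_1=us_3'$ and $s_1'=u's_3$. The class $\hat e$ is represented by a lift of the clockwise loop encircling $e$. Transport around it is
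\[s_1=us_3'\longmapsto-us_1'=-uu's_3\longmapsto uu's_1.\]
The loop encloses two zeroes of $Q$, so $L_0$ has monodromy $-1$ and $x(\hat e)=-uu'$. Choose an affine co-ordinate on $\bP(V)$ with $b=\infty$. Using $s_1+s_3\in l_2$ and $s_1'+s_3'\in l_2'$ we obtain
\begin{equation}\label{xq}
x(\hat e)=\frac{a_--l_2}{l_2'-a_-},\qquad q_e=\frac{b_--a}{b_--a_-}.
\end{equation}

Suppose that $e$ is an isolated edge with distinct end-points. The other prongs are infinite, so $l_2=a$ and $l_2'=b_-$. Hence $q_e=1+x(\hat e)$.

Now take a cycle of $k\in\{1,2\}$ edges bounding a cylinder $\cC$. Lift it to a chain of edges $e_j=[o_j,o_{j+1}]$ with the cylinder above it. The upper lines $a,b$ are the same for all $j$, and we normalise $a=0$ and $b=\infty$. Let $t_j$ be the line of the third prong at $o_j$, and put $d_j=t_{j+1}-t_j$. For $e_j$ we have $a_-=t_j$, $b_-=l_2'=t_{j+1}$ and $l_2=t_{j-1}$. So \eqref{xq} reads
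\[x(\hat e_j)=d_{j-1}/d_j,\qquad q_{e_j}=t_{j+1}/d_j.\]
The monodromy of the core curve fixes $a$ and $b$. Thus $t_{j-k}=\kappa t_j$ for a constant $\kappa$, and $\kappa=d_{j-k}/d_j=x(\hat\cC)$. It follows that $(1-\kappa)t_{j+1}=d_j+\dots+d_{j-k+1}$, which gives
\[q_{e_j}=\frac1{1-x(\hat\cC)}\quad(k=1),\qquad q_{e_j}=\frac{1+x(\hat e_j)}{1-x(\hat\cC)}\quad(k=2).\]
The classes of the edges in the cycle sum to $\hat\cC$, and each cylinder has two boundary cycles. By Lemma \ref{config}, equation \eqref{kwall} is therefore \eqref{Sell}.\qed

\section{WKB asymptotics}\label{wkb}

We now apply Section \ref{abel} to the monodromy $\cV(z,\xi,\eps)$ of the connection $\nabla-\eps^{-1}\Phi$ of Theorem \ref{bridge}. The leaves will be taken from a point $m'$ near $m$, which is held fixed as $z$ varies. Identifying nearby surfaces, we put
\[X^{m'}_{\vt\pm}(z,\xi,\eps)=X_{\vt\pm}\big(\cV(z,\xi,\eps)\big),\quad\text{computed using the leaves of }m'.\]

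\begin{prop}\label{asym}
Take $U\Subset\bT^\circ$, an open interval $I$, and a sector $S$ with $S\Subset\bH_\vt$ for all $\vt\in\overline I$. There are a ball $B$ about $m$ and $\rho>0$ such that, for all $m'\in B$ and $\vt\in I$, the maps $X^{m'}_{\vt\pm}$ are charts on $B\times U\times S_\rho$. Uniformly in all the variables,
\[X^{m'}_{\vt\pm}(z,\xi,\eps)=e^{-z/\eps}\,\xi\,\exp O(\eps).\]
\end{prop}

\begin{proof}
Choose $\delta>0$ so that the discs of radius $4\delta$ about $R$ are embedded and disjoint. Identify nearby spectral curves with $\Sigma$ by $\sigma$-equivariant diffeomorphisms which preserve the one-form on these discs, in such a way that the forms $\lambda_z$ tend uniformly to $\lambda$ as $z\to Z$. Choose $\eta\in(0,1)$ with $|\arg(e^{i\vt}/\eps)|\le\frac\pi2-3\eta$ for $\vt\in I$ and $\eps\in S$.

We first push the leaves of $m'$ away from $R$. Suppose that, in co-ordinates centred at a point of $R$, a leaf is $x\mapsto x\pm iy_0$ with $0\le y_0\le\delta$. When $y_0=0$ the sign records the side on which it passes. For $|x|\le\delta$ replace it by
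\[x\mapsto x\pm i\big(y_0+\eta(\delta-|x|)\big).\]
The modified leaves avoid the discs of radius $\eta\delta/2$ about $R$. If $B$ is small, the argument of $\lambda_z$ along them is within $2\eta$ of $\vt$.

Along a modified leaf take a bounded unimodular frame of $L\oplus\sigma^*(L)$, with bounded covariant derivative. Flat sections of $\nabla-\eps^{-1}\Phi$ satisfy a system as in Lemma \ref{ric}, with $P_{12},P_{21}=O(1)$ and $P=\eps^{-1}\lambda_z(d/dt)+O(1)$. Thus $\Re P\ge\kappa/|\eps|$ for some $\kappa>0$ and all small $\eps$. The lemma gives \eqref{hyp}, with $u_a,u_b=O(\eps)$. The original leaves are at bounded distance from the modified ones, so $\cV(z,\xi,\eps)$ is hyperbolic over $I$, with the same lines $a,b$.

By Lemma \ref{hol} the maps $X^{m'}_{\vt\pm}$ are holomorphic. They depend only on the monodromy, so Theorem \ref{bridge}(iv) gives (F1). Replacing $z$ by $tz$ at fixed $\xi$ replaces $\Phi$ by $t\Phi$, which gives (F2).

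For the asymptotics, represent a basis of $\Gamma$ by polygons which avoid the discs of radius $3\delta$ and whose sides are transverse to all directions in $\overline I$. Along a side $J$ take frames $e_1,e_2$ of $L,\sigma^*(L)$ which are flat for $\partial,\sigma^*\partial$. Let $s$ be a section of $\cL_{\vt\pm}$. Write the value of the flat section $s(y)$ at the point $y$ as $f(y)(u_b(y)e_1+e_2)$. This is a smooth matrix applied to a jump function. So $d\log f$ is the sum of jumps and of the term
\[-\eps^{-1}\lambda_z+O(|u_b|)\,dy\]
given by the differential equation.

At a jump $f\cdot(1-u_au_b)$ is unchanged, where $u_a$ is held at its appropriate one-sided value. Hence the jump of $\log f$ is $O(\eps)$ times that of $u_b$. The modified upper and lower leaves through $y$ agree up to time $t^+(y)-\delta$. As in \eqref{wr}, the jump of $u_b$ is therefore $O(e^{-t^+(y)})$, uniformly for small $\eps$. These quantities have bounded sum. So $\log f$ changes along $J$ by $-\eps^{-1}\int_J\lambda_z+O(\eps)$. Multiplying over the sides and using Theorem \ref{bridge}(iii) completes the proof.
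\end{proof}

\section{The Stokes factors}\label{stokes}

In this section we show that any two charts are related by a convergent series of the form \eqref{formal}, and deduce Theorem \ref{A}.

\subsection{Transition series}

The set $\bT^\circ$ is connected and $\pi_1(\bT^\circ)\to\pi_1(\bT)$ is onto. So $\bT^\circ$ is exhausted by relatively compact connected open sets $U'$ with the same property.

\begin{lemma}\label{fourier}
Let $X,X'$ be charts on $B\times U\times S_\rho$. Let $U'\Subset U$ be as above, and let $B'\Subset B$ be a concentric ball. There is a unique series $G$ such that $X'=G(X)$ on $B'\times U'\times S_{\rho'}$ for some $\rho'>0$. It satisfies $|G_\gamma|\le e^{A\|\gamma\|}$, and
\begin{equation}\label{supp}
G_\gamma\ne0\implies\Re(z(\gamma)/\eps)>0\quad\text{for all }z\in B',\ \eps\in S.
\end{equation}
The constants $A,\rho'$ depend only on the domains and the rate of convergence in {\rm(F3)}. For a fixed rate, each $G_\gamma$ is continuous under pointwise convergence of $X$ and $X'$.
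\end{lemma}

\begin{proof}
For small $\eps$ the map $\xi\mapsto y=e^{z/\eps}X(z,\xi,\eps)$ is close to the identity. We can therefore use $y$ in place of $\xi$ on a connected neighbourhood of $\overline{U'}$. Let $F(z,y,\eps)\in\ft$ be the branch of $\log(X'/X)$ which tends to $0$ with $\eps$.

Since $X$ is a submersion, (F1) shows that $F$ is locally constant on the level sets of $X=e^{-z/\eps}y$. So if $ye^{k(t)}$ is a path in our neighbourhood, with $k(0)=0$ and $k(1)=k$, then
\begin{equation}\label{move}
F(z+\eps k,ye^k,\eps)=F(z,y,\eps)
\end{equation}
for $z$ in any ball smaller than $B$, once $\eps$ is small.

Fix $y_0\in U'$. For given $w\in\ft$ the set of $\eps\in S_{\rho'}$ with $\eps w\in B$ is convex. Hence by (F2) we can write $F(z,y_0,\eps)=\phi(z/\eps)$ with $\phi$ holomorphic. Apply \eqref{move} to loops representing a basis $k_1,\dots,k_n$ of $\pi_1(\bT)=\operatorname{Hom}(\Gamma,2\pi i\bZ)$. We find $\phi(w+k_j)=\phi(w)$. Let $\Pi$ be the real parallelepiped spanned by the $k_j$, with total measure $1$. By periodicity and holomorphy, the integrals
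\[\phi_\gamma=\int_{\Pi}\phi(w+k)\,e^{(w+k)(\gamma)}\,dk\]
are independent of $w=z/\eps$, for $z$ in a smaller ball and $\eps$ small. The Fourier series $\phi(w)=\sum\phi_\gamma e^{-w(\gamma)}$ converges absolutely there. Now \eqref{move} gives $X'=G(X)$, with $G_\gamma=\phi_\gamma/y_0(\gamma)$.

The integral formula gives uniqueness, and together with Vitali's theorem it gives continuity. It also shows that $|\phi_\gamma|\le e^{\Re w(\gamma)}\sup_{w+\Pi}|\phi|$. Fixing $w$ gives the bound on $G_\gamma$. If $\Re(z(\gamma)/\eps)\le0$, then letting $\eps\to0$ radially gives $\phi_\gamma=0$.
\end{proof}

We call $G$ the transition series from $X$ to $X'$. It does not change when the domains are shrunk. If $B'$ has radius $\delta$, then \eqref{supp} implies $\Re(Z(\gamma)/\eps)\ge\delta\|\gamma\|/|\eps|$. So $G$ is supported in a strictly convex cone $\cK$. By absolute convergence, transition series compose as formal maps.

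\subsection{Proof of Theorem \ref{A}}

Take two canonical charts for $r$. Applying \eqref{supp} to all $S\Subset\bH_r$ shows that their transition series is supported on classes with $Z(\gamma)\in r$. This proves the uniqueness statement.

By Proposition \ref{asym}, the maps $X_{\vt\pm}=X^m_{\vt\pm}$ are canonical charts for every direction $\vt$. Order the symbols so that $\vt-<\vt<\vt+$. For two symbols $\alpha,\alpha'$ of the form $\vt\pm$, at angle less than $\pi$, let $G(\alpha',\alpha)$ be the transition series from $X_\alpha$ to $X_{\alpha'}$. We claim that
\begin{equation}\label{claim}
G(\alpha',\alpha)=\bS(\Delta)\quad\text{for }\alpha'<\alpha,
\end{equation}
where $\Delta$ is the union of the rays lying between $\alpha'$ and $\alpha$. This implies the theorem, since for non-active $r$ it gives $X_{\vt+}=X_{\vt-}$, and we take this to be $X_r$.

Fix an open interval $I$ of length less than $\pi$ containing the directions involved, and a thin sector $S$ about its mid-point. By Proposition \ref{asym} and Lemma \ref{fourier}, all transition series between the charts $X^{m'}_{\vt\pm}$, with $\vt\in I$ and $m'$ near $m$, are supported in one cone $\cK$ and satisfy one bound. Enlarging $S$ in \eqref{supp} shows also that $G(\alpha',\alpha)$ is supported on classes with $Z(\gamma)\in\overline\Delta$.

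Suppose first that $m$ is generic. Proposition \ref{jump} gives $G(\vt-,\vt+)=\bS(\ell)$ for each ray $\ell$. Work modulo classes of height above some bound. The finitely many remaining classes of $\cK$ determine finitely many directions. If $\vt'<\vt$ and none of these directions lies in $(\vt',\vt)$, then the transition series between any two directions in $(\vt',\vt)$ is trivial. By Lemma \ref{lim} so is $G(\vt'+,\vt-)$. Hence $G(\alpha',\alpha)$ is the composite of the finitely many non-trivial $\bS(\ell)$ with $\ell\subset\Delta$. The bound was arbitrary, so \eqref{claim} holds.

Now let $m$ be arbitrary, and assume that the boundary rays of $\Delta$ are disjoint from $Z(\Gamma)$. Let $m'$ be generic and close to $m$. Fix a non-zero $\gamma\in\cK\cap\Gamma$, and let $r$ be the ray of $\alpha$. As $Z(\gamma)\notin r$, there is a sector $S\subset S'\Subset\bH_r$ on which $\Re(Z(\gamma)/\eps)$ takes negative values. For $m'$ close enough to $m$, both $X^m_\alpha$ and $X^{m'}_\alpha$ are charts over $S'$. The coefficient of $\gamma$ in their transition series then vanishes, by \eqref{supp}. The same applies to $\alpha'$. So up to any given height, $G(\alpha',\alpha)$ agrees with the transition series from $X^{m'}_\alpha$ to $X^{m'}_{\alpha'}$, once $m'$ is close enough. The generic case and (D3) now give \eqref{claim}. For general $\alpha,\alpha'$ it follows by taking one-sided limits, using Lemma \ref{lim}.\qed

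\medskip
Cover the circle by finitely many intervals $I$ so that every arc of length $\pi/2$ lies in one of them. The proof then gives a constant $A$ such that, whenever $\alpha,\alpha'$ are at angle at most $\pi/2$, in either order, the series $G=G(\alpha',\alpha)$ satisfies
\begin{equation}\label{bounds}
G_\gamma\ne0\implies Z(\gamma)\in\Delta,\quad\|\gamma\|\le A|Z(\gamma)|,\quad|G_\gamma|\le e^{A|Z(\gamma)|}.
\end{equation}

\section{The Riemann-Hilbert problem on discs}\label{discs}

In this section we prove Theorem \ref{Bthm}. By Theorem \ref{A} the maps $Y^J_r$ form a local solution, so part (i) is a special case of the next lemma.

\subsection{Extension to discs}

\begin{lemma}\label{ext}
Let $Y$ be a local solution with constant term $\xi\in\bT$. There are $c>0$ and holomorphic maps
\[Y_{\vt\pm}=e^{-Z/\eps}\,\xi\,\exp(f_{\vt\pm})\colon D_\vt(c)\to\bT,\qquad|f_{\vt\pm}|\le1,\]
for all directions $\vt$, which extend $Y_r$ when $\vt$ is non-active, and have the following properties.
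\begin{itemize}
\item[(i)] If $\alpha,\alpha'$ are at an acute angle, then $Y_{\alpha'}=G(\alpha',\alpha)(Y_\alpha)$ on the intersection of their discs.
\item[(ii)] $f_{\vt\pm}\to0$ as $\eps\to0$ in the half of $D_\vt(c)$ where $\pm(\arg\eps-\vt)\ge0$.
\item[(iii)] For fixed $\eps$ the map $\vt\mapsto f_{\vt+}(\eps)$ is a jump function, with left limits $f_{\vt-}(\eps)$.
\item[(iv)] There is $y_1\in\ft$, independent of $\vt$, such that $f_{\vt\pm}=\eps y_1+O(\eps^2)$ in each $S\Subset\bH_\vt$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose finitely many non-active directions $\vt_j$ with gaps less than $\pi/8$. For $c$ large, $Y_{\vt_j}$ is defined and $|f_{\vt_j}|\le\frac12$ when $|\arg\eps-\vt_j|<\pi/4$ and $|\eps|<1/c$. Given $\eps\in D_\vt(c)$, choose $\vt_j$ at angle less than $\pi/4$ from $\arg\eps$ and less than $\pi/2$ from $\vt$. Put
\[Y_{\vt\pm}(\eps)=G(\vt\pm,\vt_j)\big(Y_{\vt_j}(\eps)\big).\]
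For all $\psi$ between $\vt$ and $\vt_j$ we have $\Re(e^{i\psi}/\eps)>c/2$, since this holds at the two ends. By \eqref{bounds} the term of the series indexed by $\gamma$ is at most $e^{-(c/2-A')|Z(\gamma)|}$, for a fixed $A'$, and $\|\gamma\|\le A|Z(\gamma)|$. So for large $c$ the sum is at most $\frac12$. The same estimate allows us to compose the series. By (RH1) and analytic continuation, the definition is therefore independent of $j$, extends $Y_r$, and satisfies (i).

For (ii) with the sign $+$, choose $\vt_j>\vt$. Each class in the series then has $\vt<\arg Z(\gamma)<\vt+\pi/2$. So each term tends to zero, and dominated convergence applies. The other sign is similar.

For (iii), the coefficient of $\gamma$ in $G(\vt+,\vt_j)$ is a step function of $\vt$. It jumps only in directions of classes of norm $O(\|\gamma\|)$, so it has $O(\|\gamma\|^n)$ steps. The series therefore converges in total variation.

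Finally, the differences between the $f_{\vt\pm}$ are exponentially small in common subsectors. Bounded holomorphic functions on sectors covering a punctured disc, with exponentially small differences, have a common asymptotic power series. This is the Ramis-Sibuya theorem \cite{LR}, and it gives (iv).
\end{proof}

\subsection{Proof of Theorem \ref{Bthm}(ii)}

Let $Y$ be a local solution with constant term $\xi\in\bT^\circ$. By (F3) and (RH2), for small $\eps\in S\Subset\bH_r$ there is a unique $\xi(\eps)$ near $\xi$ with
\[Y_r(\eps)=X_r(Z,\xi(\eps),\eps),\]
and $\xi(\eps)\to\xi$. By Theorem \ref{A} and (RH1) it is independent of $r$. So it is holomorphic on a disc about $0$. Put $\theta=\frac{d}{d\eps}\log\xi(\eps)|_{\eps=0}\in\ft$. By Proposition \ref{asym} and the Cauchy estimates, $\theta$ is the difference of the coefficients $y_1$ of $Y$ and $Y^J$.

Let $(E_\eps,\nabla_\eps,\Phi_\eps)$ correspond to $\xi(\eps)$ under Theorem \ref{bridge}. The family of local systems attached to $Y$ is by definition the monodromy of $\nabla_\eps-\eps^{-1}\Phi_\eps$. For $Y^J$ the triple is constant, so $Y^J$ is global.

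Suppose that $Y$ is global. Gluing gives a bundle $\cE$ on $C\times\bP^1$ with trivial determinant. It has a holomorphic relative connection $\mathcal D$ away from $\eps=0$, with polar part $-\eps^{-1}\Phi_0$. We claim that
\begin{equation}\label{c2}
c_2(\cE)=\frac1{2\pi i}\int_\Sigma\theta\wedge\lambda=N(Y)-N(Y^J).
\end{equation}
Take a Chern connection on $\cE$, with curvature $F$. Away from $\eps=0$, add to it the section $\Psi$ of $\operatorname{End}(\cE)\otimes\omega_C$ which makes it agree with $\mathcal D$ along $C$. The new curvature $F'$ is divisible by $d\eps$, so $\tr(F'^2)=0$. The transgression formula reduces to $\tr(F^2)=-2\,d\tr(\Psi\wedge F)$. Since $\eps\Psi\to-\Phi_0$, Stokes' theorem gives
\[c_2(\cE)=\frac1{8\pi^2}\int\tr(F^2)=\frac{i}{2\pi}\int_C\tr(\Phi_0\wedge\kappa),\]
where $d\eps\wedge\kappa$ is the component of $F$ representing the Kodaira-Spencer class of $E_\eps$ at $0$. This class is the push-forward of that of $L_\eps$, which is the $(0,1)$ part of $\theta$. Representing the latter by a form supported away from $R$ shows that the last integral is $\int_\Sigma\lambda\wedge\theta$. This proves \eqref{c2}.

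As $E_0$ is stable, there is a line bundle $P$ of degree $g-1$ with $H^*(C,E_0\otimes P)=0$ \cite{Ray}. The inverse determinant of cohomology of $\cE\otimes P$ is a line bundle on $\bP^1$ of degree $c_2(\cE)$. Its canonical section is non-zero at $0$, so $c_2(\cE)\ge0$.

If $c_2(\cE)=0$ this section vanishes nowhere, so every fibre of $\cE$ is semistable. The determinant bundle is ample on the moduli space of semistable bundles \cite{DN}. Hence the classifying map is constant, and $\cE$ is pulled back from $E_0$. Now $\tr(\Phi_\eps^2)$ is constant, so $\Phi_\eps=\Phi_0$ by Theorem \ref{bridge}(i). Then $\mathcal D+\eps^{-1}\Phi_0$ is a holomorphic map from $\bP^1$ to an affine space, and so $\nabla_\eps$ is constant too. Thus $\xi(\eps)=\xi$ and $Y=Y^J$.\qed

\section{The Riemann-Hilbert problem on half-planes}\label{half}

In this section we prove Theorem \ref{Cthm}. Let $m$ be generic, and assume that $Y$ is a local solution whose components extend meromorphically to the half-planes. We use the notation of Lemma \ref{ext}. We write $\cN$ for the set of non-active directions, and omit the sign $\pm$ for these.

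\subsection{Flat geometry}

For an active direction $\phi$ let $\gamma_\phi\in\Gamma$ be the primitive class of which all $\hat e$ and $\hat\cC$ are positive multiples. By \eqref{Sell},
\begin{equation}\label{Theta}
Y_{\phi-}(\beta)=Y_{\phi+}(\beta)\cdot\Theta_\phi\big(Y_{\phi+}(\gamma_\phi)\big)^{\la\gamma_\phi,\beta\ra},
\end{equation}
where $\Theta_\phi(u)$ is a product of factors $(1+u^k)^k$ and $(1-u^k)^{-2k}$. If $\phi$ is the direction of a cylinder then $\Theta_\phi$ has a pole at $u=1$.

Let $\cA$ be the area of $\Sigma$. The asymptotic cycle $\mu_\vt\in\Gamma\otimes\bR$ is defined by $\int_{\mu_\vt}\alpha=\cA^{-1}\int_\Sigma\alpha\wedge\Im(e^{-i\vt}\lambda)$. It satisfies
\begin{equation}\label{mu}
Z(\mu_\vt)=e^{i\vt},\qquad\mu_{\vt+\pi}=-\mu_\vt,\qquad\la\mu_\vt,\beta\ra=\cA^{-1}\Im\big(e^{-i\vt}Z(\beta)\big).
\end{equation}

We use three known facts about the translation surface $\Sigma$. The directions of cylinders are dense \cite{M1}. The number of saddle connections and cylinders of length at most $T$ is $O(T^2)$ \cite{M2}. The flow in almost every direction is uniquely ergodic \cite{KMS}.

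If $\vt\in\cN$ is uniquely ergodic and $\phi$ tends to $\vt$ through directions of cylinders, then
\begin{equation}\label{equi}
\gamma_\phi/|Z(\gamma_\phi)|\to\mu_\vt,\qquad|Z(\gamma_\phi)|\to\infty.
\end{equation}
Indeed, count intersections with a core curve and divide by its length. Any weak limit of these transverse measures is invariant for the direction $\vt$, and hence is a multiple of $|dy|$. The multiple is fixed by applying $Z$. The second statement follows because each lattice vector occurs for only one $\phi$.

\subsection{Positivity}

For the direction $\vt$ we use the variable $w=e^{i\vt}/\eps$, which ranges over the right half-plane. Extending $\log|Y_\vt|$ linearly to $\Gamma\otimes\bR$, we put
\[\Lambda_\vt(w)=-\log|Y_\vt|(\mu_\vt),\qquad\chi_\vt(w)=\Lambda_\vt(w)-\Re w.\]
These functions are harmonic apart from isolated logarithmic singularities. For $\Re w>c$ we have
\begin{equation}\label{chi}
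\chi_\vt=-\log|\xi|(\mu_\vt)-\Re f_\vt(\mu_\vt),
\end{equation}
which is uniformly bounded, and continuous in $\vt\in\cN$.

\begin{lemma}\label{pos}
For a dense set of $\vt\in\cN$ we have $\Lambda_\vt\ge0$ on the whole right half-plane.
\end{lemma}

\begin{proof}
Let $D$ be an open disc, relatively compact in the right half-plane. Take it large enough to contain a point with $\Re w>c$ at which all $\Lambda_\vt$ are positive. Fix a basis $\beta_i$ of $\Gamma$. Let $\cN_k\subset\cN$ be the set of $\vt$ for which all functions $Y_\vt(\beta_i)$ have spherical derivative at most $k$ on $D$. These sets cover $\cN$, and by Marty's theorem each defines a normal family. On $D\cap\{\Re w>c\}$ the limits of this family are identified by Lemma \ref{ext}(iii). Hence $\cN_k$ is closed in $\cN$.

The complement of $\cN$ is countable. By Baire's theorem, the open intervals $I$ with $I\cap\cN\subset\cN_k$ for some $k$ have dense union. Take such an interval. For $\phi\in I$ the maps $Y_{\phi\pm}$ extend meromorphically to $D$, as limits of the normal family, and \eqref{Theta} still holds. Fix $\vt\in I\cap\cN$, and let $D'\subset D$ be the complement of the finitely many zeroes and poles of the $Y_\vt(\beta_i)$. Then $Y_{\phi\pm}\to Y_\vt$ locally uniformly on $D'$ as $\phi\to\vt$.

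Suppose that $\vt$ is uniquely ergodic and that $\Lambda_\vt$ is negative somewhere on $D'$. Then it vanishes at some $w_0\in D'$. On a small closed disc about $w_0$ choose a branch of $\log Y_\vt$, and nearby branches of $\log Y_{\phi+}$. Let $\phi\to\vt$ through directions of cylinders. By \eqref{equi},
\[|Z(\gamma_\phi)|^{-1}\log Y_{\phi+}(\gamma_\phi)\longrightarrow\log Y_\vt(\mu_\vt).\]
The limit is non-constant and is purely imaginary at $w_0$. By Hurwitz's theorem, the functions on the left eventually take every value in a fixed interval of the imaginary axis. As $|Z(\gamma_\phi)|\to\infty$, it follows that $Y_{\phi+}(\gamma_\phi)=1$ at some point of the small disc. By \eqref{Theta} and the non-degeneracy of $\la-,-\ra$, some $Y_{\phi-}(\beta_i)$ has a zero or a pole there. This contradicts the uniform convergence.

Thus $\Lambda_\vt\ge0$ on $D$ for almost all $\vt\in I$, and by continuity for all $\vt\in I\cap\cN$. Exhaust the half-plane by discs $D$ and apply Baire's theorem again.
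\end{proof}

\begin{lemma}\label{pos2}
For all $\vt\in\cN$ we have $\chi_\vt\ge0$ on $\{\Re w>c\}$. Moreover $\log|\xi|(\mu_\vt)=0$, and $e^{i\vt}y_1(\mu_\vt)$ is real.
\end{lemma}

\begin{proof}
Take $\vt$ as in Lemma \ref{pos}. Being non-negative, $\Lambda_\vt$ is superharmonic. Let $A$ be a bound for \eqref{chi}. For large $T$, the function $\Lambda_\vt-(1-A/T)\Re w$ is bounded below on the strip $0<\Re w<T$, and its lower limit is non-negative on both edges. By the Phragm\'en-Lindel\"of principle it is non-negative. Letting $T\to\infty$ gives $\chi_\vt\ge0$, and continuity extends this to all $\vt\in\cN$.

Letting $w\to+\infty$ in \eqref{chi} gives $\log|\xi|(\mu_\vt)\le0$. Replacing $\vt$ by $\vt+\pi$ gives equality. By Lemma \ref{ext}(iv) we then have
\[\chi_\vt(w)=-\Re\big(e^{i\vt}y_1(\mu_\vt)/w\big)+O(w^{-2})\]
along every ray $|\arg w|<\pi/2$. This can be non-negative on all these rays only if $e^{i\vt}y_1(\mu_\vt)$ is real.
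\end{proof}

\subsection{Proof of Theorem \ref{Cthm}}

Fix the direction $\phi$ of a cylinder, a direction $\vt'\in\cN$ with $0<\vt'-\phi<\pi/4$, and a large number $s>c$. For $t\to+\infty$ choose $\vt=\vt(t)\in\cN$ with $t(\phi-\vt)\to1$. Put $w=s-it$ and $\eps=e^{i\vt}/w$. For $\psi\in[\vt,\vt']$ and $t$ large we have
\begin{equation}\label{re}
\Re(e^{i\psi}/\eps)=s\cos(\psi-\vt)+t\sin(\psi-\vt)\ge s,
\end{equation}
so $\eps\in D_\psi(c)$. By Lemma \ref{ext}(iii), the difference $f_\vt-f_{\vt'}$ is the sum of the jumps \eqref{Theta}. Using \eqref{mu} and \eqref{chi} we obtain
\begin{equation}\label{sum}
\chi_\vt(w)=-\Re f_{\vt'}(\eps)(\mu_\vt)+\frac1\cA\sum_{\vt<\psi<\vt'}|Z(\gamma_\psi)|\,\sin(\psi-\vt)\,\log\big|\Theta_\psi(Y_{\psi+}(\gamma_\psi))\big|.
\end{equation}

The points $\eps$ stay in a sector $S\Subset\bH_{\vt'}$, and $\Re(1/w)=O(t^{-2})$. By Lemmas \ref{ext}(iv) and \ref{pos2}, the first term is therefore $O(t^{-2})$.

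Split the sum into the contributions of individual saddle connections and cylinders. Consider one of class $\gamma$ and direction $\psi$, and put $l=|Z(\gamma)|$ and $\tau=tl\sin(\psi-\vt)$. By \eqref{re} we have $|Y_{\psi+}(\gamma)|\le e^{-(s/2-A)l-\tau}$. For large $s$, its contribution multiplied by $t$ is thus at most
\[4\cA^{-1}e^{-(s/2-A)l}\cdot\tau e^{-\tau}.\]
The first factor is summable over all saddle connections and cylinders, and the second is bounded. If $\psi>\phi$ then $\tau\to\infty$. If $\psi<\phi$ the term is eventually absent. By dominated convergence, only the direction $\phi$ survives when \eqref{sum} is multiplied by $t$.

Put $l_0=|Z(\gamma_\phi)|$. We have $e^{i\phi}/\eps=s+1-it+o(1)$, and $f_{\phi+}(\eps)\to0$ by Lemma \ref{ext}(ii). Hence
\[t\,\chi_\vt(w)=\frac{l_0}{\cA}\log\Big|\Theta_\phi\big(\xi(\gamma_\phi)\,e^{-l_0(s+1)}\,e^{il_0t}\big)\Big|+o(1).\]
The argument of $\Theta_\phi$ runs periodically around a small circle centred at $0$. The function $\log|\Theta_\phi|$ is harmonic and non-constant on the enclosed disc, and vanishes at its centre. So it is negative somewhere on the circle. Thus $\chi_\vt(w)<0$ for some arbitrarily large $t$, contradicting Lemma \ref{pos2}.\qed

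\end{document}
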